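\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\rel}{{\mathbb R}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\teich}{{\mathcal T}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\geu}{g_{euc}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newenvironment{proof}{\par\noindent{\bf Proof:}\\}{\par\hfill ///\par\medskip}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\huge\bf Conformally Constrained Willmore Minimizers\\[1ex]
in Arbitrary Genus and Codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\begin{quote}
{\bf Abstract:} We show that a constrained Willmore surface with small Lagrange multiplier is the unique global minimizer of the Willmore energy in its conformal class, provided it is close to a rigid minimal surface whose coordinates span the first eigenspace. The competitors may be branched and may have any codimension, and there is no restriction on the genus or the energy. This applies to all surfaces of constant mean curvature near a Lawson surface. Through the conformal class of each Lawson surface of genus $p\ge2$ we find a $(6p-7)$-dimensional family of classes for which the minimizer in every $S^n$ is unique and lies in a three-sphere. On a full neighbourhood of this class the infimum is attained by a smooth embedding, which gives open sets of conformal classes with smooth minimizers of arbitrarily large energy.
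\end{quote}
\vspace{1cm}

\section{Introduction}\label{intro}

The Clifford torus has the least Willmore energy among all tori. This was proved by Marques and Neves \cite{MN} in $S^3$ and recently by Ni and Wang \cite{NW} in $S^n$. Here the Willmore energy of an immersion $f:\Sigma\to S^n\subset\rel^{n+1}$ of a closed surface is
\[
\W(f)=\int_\Sigma(1+|H|^2)\dd\mu_g ,
\]
where $g=f^*\geu$, $A$ is the second fundamental form in $S^n$ and $H=\frac12\tr_gA$. It is M\"obius invariant and agrees with the Euclidean Willmore energy of a stereographic image. Throughout, $\Sigma$ is connected, oriented and of genus $p\ge1$.

A finer problem is to find the surfaces of least energy with a given conformal structure. For a point $c$ of the Teichm\"uller space $\teich$ of $\Sigma$ we put
\[
\M_n(c):=\inf\{\W(f)\ |\ f:\Sigma\to S^n\mbox{ a smooth immersion inducing }c\}.
\]
The Euler--Lagrange equation of this problem is
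\begin{equation}\label{EL}
\Delta^\perp H+\langle A^0,H\rangle^{ij}A^0_{ij}=q^{ij}A^0_{ij},
\end{equation}
see \cite{BPP,KS}. Here $A^0=A-Hg$, and the {\em multiplier} $q$ is transverse traceless, that is a symmetric two-tensor with vanishing trace and divergence. Solutions are called constrained Willmore immersions. Surfaces of constant mean curvature in $S^3$ are examples, with $q=\langle A^0,H\rangle$.

Smooth minimizers exist when $\M_n(c)<8\pi$, by work of Kuwert and Sch\"atzle \cite{KS}, Kuwert and Li \cite{KL} and Rivi\`ere \cite{R2}. Without this bound the direct method yields a surface which may be branched. Lamm and Sch\"atzle \cite{LS} proved $\M_4\le8\pi$ for tori, and they extended the existence result to tori with $\M_3(c)=8\pi$.

Few minimizers have been identified. By Li and Yau \cite{LY} and Montiel and Ros \cite{MR}, a minimal surface in a sphere with first eigenvalue $\lambda_1=2$ minimizes in its conformal class. Kusner and Wang \cite{KuW}, building on Choe and Soret \cite{CS}, applied this to the Lawson surfaces $\xi_{k,l}$ of \cite{L}. For tori which are not minimal, Ndiaye and Sch\"atzle \cite{NS1,NS2} showed that the product tori near the Clifford torus minimize in every codimension, and Heller and Ndiaye \cite{HN} treated certain non-rectangular classes in $S^3$. In higher genus, Heller and Heller \cite{HH} recently proved that a complete one-parameter family of surfaces of constant mean curvature through $\xi_{1,p}$ consists of minimizers. Their theorem requires $p$ to be large and the competitors to lie in $S^3$.

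In this paper we identify minimizers in every genus and every codimension. We call a minimal immersion $f_0:\Sigma\to S^m$, with induced metric $g_0$ and class $c_0\in\teich$, {\em admissible} if
\begin{itemize}
\item[(i)] $\lambda_1(g_0)=2$, and the $m+1$ components of $f_0$ are a basis of the first eigenspace;
\item[(ii)] $B=0$ is the only symmetric matrix for which both $\langle Bf_0,f_0\rangle$ and the tracefree part of $\langle B\,df_0,df_0\rangle$ vanish identically.
\end{itemize}
Condition (ii) follows from (i) when $m\le4$, see Lemma \ref{rigid}. Every Lawson surface $\xi_{k,l}\subset S^3$ with $k,l\ge1$ satisfies (i) by \cite{CS} and \cite{KuW} \S4, hence is admissible. Our first main result says that the theorem of Li and Yau persists for constrained Willmore surfaces near $f_0$.
\\ \ \\
{\bf Theorem \ref{main}}
{\it Let $f_0:\Sigma\to S^m$ be admissible. There are $\varepsilon,\kappa>0$ with the following property. Let $f:\Sigma\to S^m$ be a smooth constrained Willmore immersion with multiplier $q$ and
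\[
\|f-f_0\|_{C^2}+\|q\|_{C^0}\le\varepsilon .
\]
Then for every $n\ge m$ and every branched conformal immersion $h:(\Sigma,f^*\geu)\to S^n$ there is a M\"obius transformation $\Phi$ of $S^n$ with
\[
\W(h)\ge\W(f)+\kappa\,\|\Phi\circ h-f\|^2_{W^{1,2}} .
\]}
\hfill$\Box$
\\ \ \\
No closeness is assumed for $h$, so $f$ is the unique global minimizer up to M\"obius transformations. For the Clifford torus this gives a short proof of the theorem of Ndiaye and Sch\"atzle. For $\xi_{1,p}$ it extends the theorem of Heller and Heller, near the Lawson surface, to every genus and every codimension, see Corollary \ref{cmc}.

Theorem \ref{main} applies to far more than these one-parameter families.
\\ \ \\
{\bf Theorem \ref{family}}
{\it Let $f_0:\Sigma\to S^m$ be admissible, and let $d$ be the dimension of the space of transverse traceless tensors $q$ with $q^{ij}A_{ij}=0$ along $f_0$. There is a smooth submanifold $\N\subset\teich$ of codimension $d$ through $c_0$ such that $\M_n=\M_m$ on $\N$ for all $n\ge m$. For $c\in\N$ the infimum $\M_n(c)$ is attained by a smooth immersion into $S^m$, and this minimizer is unique up to M\"obius transformations of $S^n$ and reparametrization. If $m=3$, then $d=1$.}
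\hfill$\Box$
\\ \ \\
For a Lawson surface of genus $p\ge2$ we get $\dim\N=6p-7$. This hypersurface contains all nearby classes which keep one mirror symmetry, the analogues of the rectangular tori. Transversally to $\N$, the function $\M_n$ has a corner at $c_0$, see Proposition \ref{corner}. Away from $\N$ we still obtain existence.
\\ \ \\
{\bf Theorem \ref{exist}}
{\it Let $f_0:\Sigma\to S^m$ be an admissible embedding. There is a neighbourhood $U$ of $c_0$ in $\teich$ such that $\M_n(c)$ is attained by a smooth embedding for all $c\in U$ and all $n\ge m$.}
\hfill$\Box$
\\ \ \\
These results are local in $\teich$, and the size of the neighbourhoods depends on $f_0$. In particular they do not cover the whole family of \cite{HH}, and they do not decide Kusner's conjecture that $\xi_{1,p}$ minimizes among all surfaces of genus $p$.

The proof of Theorem \ref{main} uses no compactness or regularity theory for the competitor. We test the mean curvature vector of $h$ against that of $f$. The divergence structure of the Willmore equation, which is due to Rivi\`ere \cite{R1}, then leads to an exact formula for $\W(h)-\W(f)$. Second derivatives of $h$ enter this formula only through a square. The other terms are the quadratic form of $-\Delta-2$, evaluated on $h-f$, and errors bounded by a small multiple of $\|h-f\|_{W^{1,2}}^2$, however far $h$ is from $f$.

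We make this quadratic form coercive by the balancing argument of Hersch \cite{He} and Li and Yau \cite{LY}, together with condition (ii). The use of conformality to modify the Dirichlet integral goes back to Montiel and Ros \cite{MR}. Gaps in the spectrum are used for $W^{1,2}$-stability in \cite{KNPS} and in \cite{HH} \S7.

\section{Constrained Willmore minimizers in arbitrary codimension}\label{mini}

Branched conformal immersions are understood in the sense of \cite{KL}. We only need the following properties, which are clear for smooth conformal immersions. Such a map $h:(\Sigma,g)\to S^n$ belongs to $W^{2,2}\cap W^{1,\infty}$ and satisfies
\begin{equation}\label{conf}
h^*\geu=e\,g,\qquad \Delta_gh+2eh=2eH_h,\qquad e:=\tfrac12|dh|_g^2>0\ \mbox{ almost everywhere.}
\end{equation}
Its energy $\W(h)=\int(1+|H_h|^2)\,e\dd\mu_g$ is finite and M\"obius invariant.

We regard $S^m$ as a great sphere in $S^n$. For a symmetric two-tensor $T$ and vector valued maps $u,v$ we write
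\[
T(du,dv):=T^{ij}\langle\partial_iu,\partial_jv\rangle,\qquad \dv(T\,du):=\nabla_i(T^{ij}\partial_ju),
\]
and we put
\[
Q_g(v):=\int_\Sigma\big(|dv|_g^2-2|v|^2\big)\dd\mu_g .
\]
We begin with the form of Rivi\`ere's divergence identity which we need.

\begin{lemma}\label{div}
Let $f:\Sigma\to S^m$ be a constrained Willmore immersion with multiplier $q$. Then the $\rel^{m+1}$-valued function $H$ satisfies
\begin{equation}\label{divform}
\Delta_gH=\dv(S\,df),\qquad S:=q-2\langle A^0,H\rangle-|H|^2g .
\end{equation}
\end{lemma}
\begin{proof}
Since $\nabla_i\partial_jf=A_{ij}-g_{ij}f$, every symmetric tracefree tensor $T$ satisfies
\begin{equation}\label{divT}
\dv(T\,df)=(\nabla_iT^{ij})\,\partial_jf+T^{ij}A^0_{ij}.
\end{equation}
Put $P:=\langle A^0,H\rangle$, so that $\langle A,H\rangle=P+|H|^2g$. The Codazzi equation $\nabla^iA_{ij}=2\nabla_j^\perp H$ gives $\nabla_iP^{ij}=\langle A^{ij},\nabla^\perp_iH\rangle$. We take the divergence of
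\[
\partial_iH=\nabla_i^\perp H-(P+|H|^2g)_i^{\,j}\,\partial_jf
\]
and obtain, using (\ref{divT}) for $P$,
\begin{align*}
\Delta_gH&=\Delta^\perp H-(\nabla_iP^{ij})\,\partial_jf-\dv\big((P+|H|^2g)\,df\big)\\
&=\Delta^\perp H+P^{ij}A^0_{ij}-\dv\big((2P+|H|^2g)\,df\big).
\end{align*}
By (\ref{EL}) and (\ref{divT}), the first two terms add up to $q^{ij}A^0_{ij}=\dv(q\,df)$.
\end{proof}

Next we compute the difference of the energies of $f$ and an arbitrary competitor. There is no smallness assumption in the following identity.

\begin{proposition}\label{identity}
Let $f$, $g$, $H$ and $S$ be as in Lemma \ref{div}, and let $h:(\Sigma,g)\to S^n$, $n\ge m$, be a branched conformal immersion. With $v:=h-f$ and $e$ as in (\ref{conf}),
\begin{align}\label{id}
\W(h)-\W(f)=\ &\frac12Q_g(v)+\int_\Sigma|H_h-H|^2e\dd\mu_g\nonumber\\
&+\int_\Sigma\Big(\frac12S(dv,dv)+2(e-1)\langle H,v\rangle\Big)\dd\mu_g .
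\end{align}
\end{proposition}
\begin{proof}
All integrals are taken with respect to $\mu_g$. From (\ref{conf}) and $\langle H,h\rangle=\langle H,v\rangle$ we get
\[
e|H_h|^2=e|H_h-H|^2+\langle\Delta_gh,H\rangle+2e\langle H,v\rangle-e|H|^2 .
\]
Lemma \ref{div} yields
\[
\int\langle\Delta_gh,H\rangle=\int\langle h,\Delta_gH\rangle=-\int S(dh,df).
\]
As $\tr_gS=-2|H|^2$ and both maps are conformal, we have $S(dh,dh)=-2e|H|^2$ and $S(df,df)=-2|H|^2$. Therefore
\[
-e|H|^2-S(dh,df)=\tfrac12S(dv,dv)+|H|^2 ,
\]
and so
\begin{equation}\label{id1}
\W(h)=\int\Big(e+|H|^2+2e\langle H,v\rangle+\tfrac12S(dv,dv)+e|H_h-H|^2\Big).
\end{equation}
Finally $e=1+\langle df,dv\rangle+\frac12|dv|^2$. Moreover $\Delta_gf=2H-2f$, and $|h|=|f|=1$ gives $2\langle f,v\rangle=-|v|^2$. Hence
\begin{equation}\label{id2}
\int e=\int\big(1-2\langle H,v\rangle\big)+\tfrac12Q_g(v).
\end{equation}
Inserting this into (\ref{id1}) proves (\ref{id}).
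\end{proof}

From now on $f_0:\Sigma\to S^m$ is admissible. We write $\mu_0=\mu_{g_0}$ and $Q_0=Q_{g_0}$, and $\|\cdot\|$ is the $W^{1,2}$-norm with respect to $g_0$. Matrices carry the Hilbert--Schmidt norm. All constants depend only on $f_0$, and in particular not on $n$.

The form $Q_0$ is negative on constants and vanishes on linear images of $f_0$. The next lemma removes the constants by a M\"obius transformation and controls the linear images by (ii). For $h\in W^{1,2}(\Sigma,S^n)$ we measure the failure of conformality by
\[
D_g(h):=\int_\Sigma\big|(h^*\geu)^0\big|_g\dd\mu_g ,
\]
where the superscript $0$ denotes the tracefree part with respect to $g$.

\begin{lemma}\label{coercive}
There are $\delta,\kappa_0,C>0$ with the following property. Let $f:\Sigma\to S^m$ be an immersion with $\|f-f_0\|_{C^1}\le\delta$ and $g=f^*\geu$. Let $h\in W^{1,2}(\Sigma,S^n)$, $n\ge m$, be a map all of whose fibres have measure zero. Then there is a M\"obius transformation $\Phi$ of $S^n$ such that $v:=\Phi\circ h-f$ satisfies
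\[
Q_g(v)\ge\kappa_0\|v\|^2-C\,D_g(\Phi\circ h)^2 .
\]
\end{lemma}
\begin{proof}
By (i) the matrix $\int f_0f_0^T\dd\mu_0$ is positive definite. So for small $\delta$ the matrix $G:=\int ff_0^T\dd\mu_0$ has a bounded inverse. Since $\int f_0\dd\mu_0=0$, the vector $b:=-G^{-1}\int f\dd\mu_0$ satisfies $|b|\le C\delta$. Then
\[
\nu:=(1+\langle b,f_0\rangle)\,\mu_0
\]
is a positive measure with $\int f\dd\nu=0$. The measure $h_*\nu$ has no atoms. By the lemma of Hersch, see \cite{He,LY}, we may therefore assume after a M\"obius transformation that $\int h\dd\nu=0$.

We decompose
\[
h=Mf+w,\qquad M:=\Big(\int hf_0^T\dd\mu_0\Big)G^{-1}:\rel^{m+1}\to\rel^{n+1}.
\]
Since $|h|=1$, we have $|M|\le C$. Composing $h$ with an element of $O(n+1)$ preserves the balancing condition. By the polar decomposition we may thus assume that $M$ is a symmetric, positive semidefinite endomorphism of $\rel^{m+1}$.

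By construction $\int wf_0^T\dd\mu_0=0$ and $\int w\dd\nu=0$, hence also $\int w\dd\mu_0=0$. If $\lambda>2$ is the next eigenvalue of $g_0$, then (i) gives
\begin{equation}\label{gap}
Q_0(w)\ge\gamma\|w\|^2,\qquad\gamma:=\frac{\lambda-2}{\lambda+1}>0 .
\end{equation}

It remains to estimate $M-I$. For symmetric matrices $B$ put
\[
N_f(B):=\int_\Sigma\Big(|\langle Bf,f\rangle|+\big|\langle B\,df,df\rangle^0\big|_g\Big)\dd\mu_g .
\]
By (ii), $N_{f_0}$ is a norm, and clearly $|N_f(B)-N_{f_0}(B)|\le C\delta|B|$. Therefore $|B|\le CN_f(B)$ for small $\delta$. We apply this to $B:=M^2-I$. From $|h|=|f|=1$ and $f^*\geu=g$ we see that
\begin{align*}
\langle Bf,f\rangle&=-2\langle Mf,w\rangle-|w|^2,\\
\langle B\,df,df\rangle^0&=\big(h^*\geu-\langle M\,df,dw\rangle-\langle dw,M\,df\rangle-w^*\geu\big)^0 .
\end{align*}
With $D:=D_g(h)$ this yields $|B|\le C(\|w\|+\|w\|^2+D)$. We also know that $|B|\le C$. Distinguishing the cases $\|w\|\le1$ and $\|w\|\ge1$, we can omit the quadratic term. As $|s-1|\le|s^2-1|$ for $s\ge0$, we have $|M-I|\le|B|$. Since $v=(M-I)f+w$, we conclude
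\begin{equation}\label{vw}
|M-I|+\|v\|\le C(\|w\|+D).
\end{equation}

Now $v$ differs from $(M-I)f_0+w$ by a map of norm at most $C\delta|M-I|$, and $(M-I)f_0$ lies in the kernel of the bilinear form of $Q_0$. Moreover $|Q_g(v)-Q_0(v)|\le C\delta\|v\|^2$. By (\ref{gap}) and (\ref{vw}),
\[
Q_g(v)\ge\gamma\|w\|^2-C\delta(\|w\|+D)^2\ge\frac\gamma2\|w\|^2-CD^2
\]
for small $\delta$. Another application of (\ref{vw}) completes the proof.
\end{proof}

The first main theorem follows from the last two results.

\begin{theorem}\label{main}
Let $f_0:\Sigma\to S^m$ be admissible. There are $\varepsilon,\kappa>0$ with the following property. Let $f:\Sigma\to S^m$ be a smooth constrained Willmore immersion with multiplier $q$ and
\[
\|f-f_0\|_{C^2}+\|q\|_{C^0}\le\varepsilon .
\]
Then for every $n\ge m$ and every branched conformal immersion $h:(\Sigma,f^*\geu)\to S^n$ there is a M\"obius transformation $\Phi$ of $S^n$ with
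\[
\W(h)\ge\W(f)+\kappa\,\|\Phi\circ h-f\|^2_{W^{1,2}} .
\]
\end{theorem}
\begin{proof}
As $dh\ne0$ almost everywhere, the fibres of $h$ have measure zero. We take $\Phi$ from Lemma \ref{coercive} and replace $h$ by $\Phi\circ h$, which affects neither the energy nor the conformality. Then $D_g(h)=0$, so $v=h-f$ satisfies $Q_g(v)\ge\kappa_0\|v\|^2$.

Since $f_0$ is minimal, $|H|+|S|\le C\varepsilon$ on $\Sigma$. We have $|e-1|\le\sqrt2\,|dv|+\frac12|dv|^2$, and $|v|\le2$ because both maps take values in the unit sphere. Therefore, pointwise,
\[
\Big|\frac12S(dv,dv)+2(e-1)\langle H,v\rangle\Big|\le C\varepsilon\big(|dv|^2+|v|^2\big).
\]
Proposition \ref{identity} now gives
\[
\W(h)-\W(f)\ge\Big(\frac{\kappa_0}2-C\varepsilon\Big)\|v\|^2+\int_\Sigma|H_h-H|^2e\dd\mu_g .
\]
For small $\varepsilon$ the assertion holds with $\kappa=\kappa_0/4$.
\end{proof}

To apply the theorem, we check that (ii) is no restriction in codimension one and two.

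\begin{lemma}\label{rigid}
A minimal immersion $f_0:\Sigma\to S^m$, $m\le4$, with linearly independent components satisfies (ii).
\end{lemma}
\begin{proof}
Suppose that $B\ne0$ violates (ii), and let $r$ be its rank. Differentiating $\langle Bf_0,f_0\rangle=0$ gives $\langle Bf_0,df_0\rangle=0$. Taking the divergence and using $\Delta f_0=-2f_0$, we see that the trace of $\langle B\,df_0,df_0\rangle$ vanishes. Hence for every $x\in\Sigma$ the three-dimensional space $E_x:=\rel f_0(x)+df_0(T_x\Sigma)$ is totally isotropic for $B$.

If $r\le2$, the zero set of the quadratic form is contained in the union of two hyperplanes. Then an open part of the surface lies in a hyperplane, and by analyticity so does the whole surface. This is excluded.

If $r\ge3$, we use that a totally isotropic subspace has dimension at most $m+1-\lceil r/2\rceil$. This forces $m=4$ and $r\in\{3,4\}$, and each $E_x$ is maximal. Thus a fixed vector $0\ne a\in\ker B$ belongs to every $E_x$, that is $a=uf_0+df_0(\nabla u)$ with $u=\langle a,f_0\rangle$. The normal part of the derivative of this equation reads $A(\nabla u,\cdot)=0$. As $A$ is symmetric and tracefree, it vanishes where $\nabla u\ne0$. This set is dense, since $u$ is a non-constant eigenfunction. So $f_0$ is totally geodesic, again a contradiction.
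\end{proof}

\begin{corollary}\label{cmc}
Every Lawson surface $\xi_{k,l}$, $k,l\ge1$, has a $C^2$-neighbourhood in which each immersion into $S^3$ of constant mean curvature is, up to M\"obius transformations, the unique minimizer of $\W$ among all branched conformal immersions of its Riemann surface into $S^n$, for every $n\ge3$. For $\xi_{1,p}$, $p\ge2$, such surfaces exist for all sufficiently small values of the mean curvature.
\end{corollary}
\begin{proof}
The surface $\xi_{k,l}$ is admissible by \cite{CS}, \cite{KuW} \S4 and Lemma \ref{rigid}. If $\nabla^\perp H=0$, then $q=\langle A^0,H\rangle$ is transverse traceless by the Codazzi equation, and (\ref{EL}) holds. This multiplier is small when the immersion is $C^2$-close to a minimal one. Hence Theorem \ref{main} applies.

Kapouleas and Wiygul \cite{KaW} proved that all Jacobi fields of $\xi_{1,p}$, $p\ge2$, are induced by rotations. For small $t\in\rel$ the implicit function theorem therefore gives a critical point of ${\rm Area}-2t\,{\rm Vol}$ among the normal graphs orthogonal to these fields. By rotational invariance it is critical for all variations, exactly as in the proof of Theorem \ref{family} below. It has constant mean curvature $t$ with respect to the inner normal.
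\end{proof}

\section{Infimal Willmore energy near the conformal class of a minimal surface}\label{infi}

In this section we vary the conformal class. We use the following facts on the projection $\pi$ from the space of metrics to $\teich$, see \cite{FT,T}. It is a smooth submersion in the $W^{s,2}$-topology for $s>3$. The kernel of $D\pi(g)$ consists of the tensors $ug+L_\xi g$, where $u$ is a function and $\xi$ a vector field. The pull-back of a covector at $\pi(g)$ has the form $k\mapsto\int\langle q,k\rangle\dd\mu_g$ with a unique transverse traceless tensor $q$, which depends smoothly on $g$ and on the covector. In particular $k\mapsto\pi(g_0+k)$, for small transverse traceless $k$, parametrizes a neighbourhood of $c_0$.

\begin{theorem}\label{family}
Let $f_0:\Sigma\to S^m$ be admissible, and let $d$ be the dimension of the space of transverse traceless tensors $q$ with $q^{ij}A_{ij}=0$ along $f_0$. There is a smooth submanifold $\N\subset\teich$ of codimension $d$ through $c_0$ such that $\M_n=\M_m$ on $\N$ for all $n\ge m$. For $c\in\N$ the infimum $\M_n(c)$ is attained by a smooth immersion into $S^m$, and this minimizer is unique up to M\"obius transformations of $S^n$ and reparametrization. If $m=3$, then $d=1$.
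\end{theorem}
\begin{proof}
We construct solutions of (\ref{EL}) with small multiplier and apply Theorem \ref{main}. For a small normal field $\varphi\in W^{8,2}$ along $f_0$ put
\[
f_\varphi:=\frac{f_0+\varphi}{|f_0+\varphi|},\qquad\tau(\varphi):=\pi(f_\varphi^*\geu).
\]
The first variation of the metric at $f_0$ is $-2\langle A,\varphi\rangle$. Hence the annihilator of the image $V$ of $D\tau(0)$ is the space in the statement, and $V$ has codimension $d$. We choose a complement $V'$ of $V$ in $T_{c_0}\teich$ and a chart of $\teich$ with values in $V\oplus V'$ which sends $c_0$ to $0$ and has the identity as its differential there. In this chart we write $\tau=(\tau_1,\tau_2)$.

Let $K$ be the space of normal parts along $f_0$ of the conformal Killing fields of $S^m$, and let $K^\perp$ be its $L^2$-orthogonal complement. By M\"obius invariance, $K$ lies in the kernel of $D\tau(0)$ and in the kernel of the Hessian $L$ of $\W$ at $f_0$. The operator $L$ is self-adjoint and elliptic of order four.

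We claim that for smooth normal fields $\varphi$
\begin{equation}\label{nondeg}
D\tau(0)\varphi=0,\quad\int\langle L\varphi,\varphi\rangle\dd\mu_0=0\quad\Longrightarrow\quad\varphi\in K .
\end{equation}
By the first condition there is a vector field $\xi$ such that $v=\varphi+df_0(\xi)$ is infinitesimally conformal, that is
\begin{equation}\label{infconf}
\big(\langle df_0,dv\rangle+\langle dv,df_0\rangle\big)^0=0 .
\end{equation}
The linear map $a\mapsto\int(a-\langle a,f_0\rangle f_0)\dd\mu_0$ is positive definite. After adding one of the conformal Killing fields $a-\langle a,f_0\rangle f_0$ to $v$, we can therefore assume $\int v\dd\mu_0=0$. This preserves (\ref{infconf}) and changes the normal part of $v$ by an element of $K$.

Consider $h_s:=(f_0+sv)/|f_0+sv|$. By (\ref{infconf}) the tracefree part of $h_s^*\geu$ is $O(s^2)$, so the area of $h_s$ differs from its Dirichlet energy by $O(s^4)$. Formula (\ref{id2}) did not use conformality, and it gives
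\[
\W(h_s)\ge{\rm Area}(h_s)=\W(f_0)+\frac{s^2}2Q_0(v)+O(s^3).
\]
As $f_0$ is critical for $\W$, the second derivative of the left hand side at $s=0$ equals $\int\langle L\varphi,\varphi\rangle\dd\mu_0=0$. Thus $Q_0(v)\le0$, and (i) implies $v=Mf_0$ for a matrix $M$. By $\langle v,f_0\rangle=0$, (\ref{infconf}) and (ii), the symmetric part of $M$ vanishes. So $v$ is a Killing field, and (\ref{nondeg}) follows.

For $\lambda\in V^*$ let $E(\varphi,\lambda)\in W^{4,2}$ be the $L^2(\mu_0)$-gradient of
\[
\varphi\mapsto\W(f_\varphi)-\lambda(\tau_1(\varphi)).
\]
By the first variation formulas, $E$ is the difference of the two sides of (\ref{EL}) for $f_\varphi$, up to a bundle isomorphism depending smoothly on $\varphi$ and $\nabla\varphi$. The multiplier $q=q(\varphi,\lambda)$ is smooth in $\varphi$ and linear in $\lambda$. With $\Pi$ the projection onto $K^\perp$, we consider the smooth map
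\begin{gather*}
(W^{8,2}\cap K^\perp)\times V^*\to(W^{4,2}\cap K^\perp)\times V,\\
(\varphi,\lambda)\mapsto\big(\Pi E(\varphi,\lambda),\tau_1(\varphi)\big),
\end{gather*}
defined near the origin. Its derivative at the origin,
\[
(\varphi,\lambda)\mapsto\big(L\varphi-D\tau(0)^*\lambda,\ D\tau(0)\varphi\big),
\]
is a Fredholm operator of index zero. If $(\varphi,\lambda)$ is in the kernel, then $\varphi$ is smooth and
\[
\int\langle L\varphi,\varphi\rangle\dd\mu_0=\lambda\big(D\tau(0)\varphi\big)=0 .
\]
Hence $\varphi=0$ by (\ref{nondeg}), and then $\lambda=0$ because $D\tau(0)$ maps onto $V$. The inverse function theorem yields, for small $t\in V$, a locally unique solution $(\varphi_t,\lambda_t)$ of $\Pi E=0$, $\tau_1=t$. It depends smoothly on $t$ and vanishes for $t=0$.

So far we know that $E(\varphi_t,\lambda_t)\in K$. Both $\W$ and the Teichm\"uller class are invariant under M\"obius transformations and under isotopies of $\Sigma$. Therefore $E(\varphi_t,\lambda_t)$ is orthogonal to the variations of the graph function which are induced by conformal Killing fields along $f_{\varphi_t}$. As $t\to0$ these variations converge in $L^2$ to the corresponding elements of $K$. Since $K$ has finite dimension, $E(\varphi_t,\lambda_t)=0$ for small $t$.

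Thus $f_{\varphi_t}$ is a constrained Willmore immersion, and it is smooth by elliptic regularity. As $t\to0$ it converges to $f_0$ in $C^2$, and its multiplier tends to zero uniformly. By Theorem \ref{main}, the graph
\[
\N:=\{(t,\tau_2(\varphi_t))\ |\ t\in V\mbox{ small}\}
\]
has the required properties.

Finally let $m=3$. The scalar second fundamental form of $f_0$ is the real part of a holomorphic quadratic differential $\phi\not\equiv0$. A transverse traceless tensor is the real part of a holomorphic quadratic differential $\psi$, and $q^{ij}A_{ij}=0$ says that the meromorphic function $\psi/\phi$ is purely imaginary. It is therefore constant. So the space in question is spanned by
\begin{equation}\label{q0}
q_0:={\rm Re}(i\phi),
\end{equation}
and $d=1$.
\end{proof}

\noindent{\large\bf Remark:}\\
Let $m=3$, and suppose that $\rho\circ f_0=f_0\circ\sigma$, where $\rho$ is the reflection in a great two-sphere and $\sigma$ is an orientation reversing involution of $\Sigma$. The Lawson surfaces have such symmetries. Then $\N$ can be chosen to contain all $\sigma$-invariant classes near $c_0$. Indeed, choose $V'$ and the chart so that $\sigma$ acts linearly and preserves $V\oplus V'$. Since $\sigma$ preserves the scalar second fundamental form and reverses the orientation, we have $\sigma^*q_0=-q_0$. Hence $\sigma$ acts as $-1$ on $V'$, and the invariant classes are the points $(t,0)$ with $\sigma t=t$. For such $t$ the immersion $f_{\varphi_t}$ is symmetric by local uniqueness, so that $\tau_2(\varphi_t)=0$.
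\hfill$\Box$
\\ \ \\
For the classes outside $\N$ we compare with $f_0$ itself. In the following, $k$ is transverse traceless with respect to $g_0$, and $|k|_\infty$ is its supremum norm.

\begin{lemma}\label{near}
Let $|k|_\infty\le1/2$, and let $h:(\Sigma,g_0+k)\to S^n$, $n\ge m$, be a branched conformal immersion with $\W(h)\le\W(f_0)+1$. Then, after a M\"obius transformation,
\[
\frac{\kappa_0}2\|h-f_0\|^2+\int_\Sigma|H_h|^2\dd\mu_h\le\W(h)-\W(f_0)+C|k|_\infty^2 ,
\]
where $\mu_h$ is the induced area measure.
\end{lemma}
\begin{proof}
We normalize $h$ by Lemma \ref{coercive} with $f=f_0$. With $e:=\frac12|dh|_{g_0}^2$ we have
\begin{equation}\label{hk}
h^*\geu=e\,(g_0+k),\qquad\mu_h=e\sqrt{1-|k|^2/2}\ \mu_0 .
\end{equation}
The area of $h$ is at most $\W(h)$, so $\int e\dd\mu_0\le C$ and $D_{g_0}(h)\le C|k|_\infty$. By (\ref{id2}) and Lemma \ref{coercive},
\[
\mu_h(\Sigma)\ge\int e\dd\mu_0-C|k|_\infty^2\ge\W(f_0)+\frac{\kappa_0}2\|h-f_0\|^2-C|k|_\infty^2 .
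\]
Adding $\int|H_h|^2\dd\mu_h$ to both sides gives the assertion.
\end{proof}

The tangent space of $\N$ at $c_0$ is the annihilator of the tensor $q_0$ in (\ref{q0}). The next proposition shows that $\M_n$ grows at least linearly in all other directions.

\begin{proposition}\label{corner}
Let $f_0:\Sigma\to S^3$ be admissible. There are $\alpha,C>0$ such that for all small $k$ and all $n\ge3$
\[
\M_n\big(\pi(g_0+k)\big)\ge\W(f_0)+\alpha\,\Big|\int_\Sigma\langle q_0,k\rangle\dd\mu_0\Big|-C|k|_\infty^2 .
\]
In particular $\M_n$ is not differentiable at $c_0$.
\end{proposition}
\begin{proof}
It suffices to consider immersions $h$ as in Lemma \ref{near}. Put $v=h-f_0$. By (\ref{divT}) we have $\dv(q_0\,df_0)=0$. Together with (\ref{hk}) this gives
\[
\int e\,\langle q_0,k\rangle\dd\mu_0=\int q_0(dh,dh)\dd\mu_0=\int q_0(dv,dv)\dd\mu_0 .
\]
Since
\begin{equation}\label{e1}
\int|e-1|\dd\mu_0\le C(\|v\|+\|v\|^2),
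\end{equation}
we obtain $|\int\langle q_0,k\rangle\dd\mu_0|\le C(\|v\|^2+|k|_\infty^2)$, and Lemma \ref{near} yields the inequality. For the last assertion we take $k=\pm sq_0$ and note that $\M_n(c_0)=\W(f_0)$.
\end{proof}

We finish with the existence theorem. The bound $8\pi$ is usually needed to exclude branch points. Here it is replaced by the smallness of $\int|H_h|^2\dd\mu_h$ in Lemma \ref{near}.

\begin{theorem}\label{exist}
Let $f_0:\Sigma\to S^m$ be an admissible embedding. There is a neighbourhood $U$ of $c_0$ in $\teich$ such that $\M_n(c)$ is attained by a smooth embedding for all $c\in U$ and all $n\ge m$.
\end{theorem}
\begin{proof}
We use three known results.
\begin{itemize}
\item[(a)] $\M_m$ is upper semicontinuous on $\teich$, see \cite{KS}.
\item[(b)] In every class $c$ there is a branched conformal immersion $h$ into $S^n$ with $\W(h)\le\M_n(c)$. It is obtained as a weak limit of a minimizing sequence, see \cite{KL} Proposition 4.1.
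\item[(c)] If this $h$ has no branch points, then it is a smooth minimizer, by \cite{KL} Theorem 3.1 and \cite{KS} Theorem 7.4.
\end{itemize}
The statements (b) and (c) are combined in the same way in \cite{LS} \S3.

Let $c=\pi(g_0+k)$ and let $h$ be as in (b), parametrized conformally with respect to $g_0+k$. We write $o(1)$ for quantities which tend to zero as $k\to0$, uniformly in $n$. By (a),
\[
\W(h)\le\M_n(c)\le\M_m(c)\le\W(f_0)+o(1).
\]
After a M\"obius transformation, Lemma \ref{near} and (\ref{e1}) give
\begin{equation}\label{small}
\|h-f_0\|+\int|e-1|\dd\mu_0+\int|H_h|^2\dd\mu_h=o(1).
\end{equation}

For $y\in S^n$ let $\theta(y)$ be the number of preimages of $y$ under $h$, counted with multiplicity. We apply Simon's monotonicity formula \cite{S} in $\rel^{n+1}$; for branched immersions see \cite{KL} \S3. Half the trace of the Euclidean second fundamental form is $H_h-h$, which has squared length $1+|H_h|^2$. With $\Omega:=h^{-1}(B_r(y))$ we obtain
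\begin{align*}
\pi\,\theta(y)&\le\frac{\mu_h(\Omega)}{r^2}+\frac1{r^2}\int_\Omega\langle H_h-h,h-y\rangle\dd\mu_h+\frac14\int_\Omega(1+|H_h|^2)\dd\mu_h\\
&\le\frac32\,\frac{\mu_h(\Omega)}{r^2}+\frac34\int_\Omega(1+|H_h|^2)\dd\mu_h .
\end{align*}
As $f_0$ is a smooth embedding, we can fix $r\le1/10$ such that every ball of radius $11r/10$ contains a part of $f_0(\Sigma)$ of area at most $\frac54\pi r^2$. This choice does not depend on $n$, since a ball in $\rel^{n+1}$ meets $\rel^{m+1}$ in a ball which is not larger. On $\Omega$ we have $f_0\in B_{11r/10}(y)$ or $|h-f_0|\ge r/10$. So (\ref{hk}) and (\ref{small}) imply $\mu_h(\Omega)\le\frac54\pi r^2+o(1)$, uniformly in $y$. It follows that
\[
\theta(y)\le\frac{15}8+\frac1{100}+o(1)<2
\]
for small $k$. Hence $h$ is injective and has no branch points, and (c) completes the proof.
\end{proof}

\begin{corollary}
For every $\Lambda>0$ there are a genus $p$ and a non-empty open set $U\subset\teich$ such that, for all $c\in U$ and all $n\ge3$, the infimum $\M_n(c)$ exceeds $\Lambda$ and is attained by a smooth embedding.
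\end{corollary}
\begin{proof}
By its construction in \cite{L}, the surface $\xi_{l,l}$ contains all great circles which join one of $2l+2$ equally spaced points on a great circle to one of $2l+2$ equally spaced points on the polar circle. Given a small $r>0$, it is therefore $r$-dense in $S^3$ for large $l$. There are then at least $r^{-3}/C$ disjoint balls of radius $r$ with centres on $\xi_{l,l}$, and by monotonicity each contains area at least $r^2/C$, with an absolute constant $C$. Hence $\W(\xi_{l,l})\to\infty$ as $l\to\infty$. We choose $l$ with $\W(\xi_{l,l})>\Lambda$ and apply Proposition \ref{corner} and Theorem \ref{exist}.
\end{proof}

\end{document}
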